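\documentclass[oneside,reqno,10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Short sums for newforms of prime power level]{Short sums and subconvexity for newforms of prime power level on $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

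\begin{abstract}
We show that the Rankin--Selberg coefficients of any two distinct newforms on $\PGL_n$ of principal level $T$, a power of a fixed prime, cancel with a power saving in sums of length $T^{n(n-1)/2+\eps}$. This gives depth aspect subconvex bounds in every rank, for arbitrary local components, throughout a range in which the conductor drops.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix an integer $n\geq 2$ and a prime $p$, and put $d:=n(n-1)/2$. For each power $T=p^c$, let $\mathcal{A}(T)$ denote the set of isobaric sums of unitary cuspidal representations over $\Q$, of total degree $n$, having a nonzero vector fixed by the principal congruence subgroup of level $T$. Let $\mathcal{A}_0(T)$ denote the subset of cuspidal ones. Every newform on $\GL_n$ of $p$-power conductor belongs to some $\mathcal{A}_0(T)$, and the least such $T$ measures its \emph{depth}.

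We consider pairs $\pi\in\mathcal{A}_0(T)$, $\pi'\in\mathcal{A}(T)$, with central characters $\omega,\omega'$, such that
\begin{equation}\label{eq:standing}
\pi'\not\cong\pi\otimes|\det|^{it}\ \text{ for all }t\in\R,\qquad \cond(\omega/\omega')\leq T^{1/3}.
\end{equation}
Any two distinct members of $\mathcal{A}_0(T)$ with trivial central character qualify. Let $C$ be the arithmetic conductor of $L(s,\pi\times\tilde\pi')$; one has $C\leq T^{n^2}$. Let $C_\infty\geq 2$ be an upper bound for the archimedean parameters of $\pi$ and $\pi'$. Write $L^p(s)=\sum_{p\nmid m}\lambda(m)m^{-s}$ for the $L$-function with its factor at $p$ removed, and for fixed $V\in C_c^\infty(\R_+^\times)$ set
\[
S(X):=\sum_{p\nmid m}\lambda(m)V(m/X).
\]
The trivial estimate and the functional equation give respectively (see \S\ref{sec:deduction})
\begin{equation}\label{eq:classical}
S(X)\ll C_\infty^{B}T^\eps X^{1+\eps},\qquad S(X)\ll C_\infty^{B}T^\eps C^{1/2}.
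\end{equation}
Here and below $B$ depends only on $n$, while implied constants may depend on $n,p,\eps,V$. The subconvexity problem amounts to finding cancellation when $X$ is near $C^{1/2}$.

For standard $L$-functions on $\GL_2$ that problem was settled by Michel and Venkatesh \cite{MV}. In general rank it has been treated by amplification, in work of Nelson \cite{N2}, Marshall \cite{Mar}, Yang \cite{Yang} and Hu--Nelson \cite{HN1,HN2}. Those works require the conductor to be as large as the depth permits. When it is smaller, one says that the conductor \emph{drops}, and in \cite[\S1]{HN1} it is posed as an open problem to obtain a subconvex bound on $\GL_3$ or higher in such a case. In this article we give a method that is insensitive to the drop.

\begin{theorem}\label{thm:global}
For each $\eps>0$ there is $\delta=\delta(n,\eps)>0$ such that for all $\pi\in\mathcal{A}_0(T)$ and $\pi'\in\mathcal{A}(T)$ satisfying \eqref{eq:standing},
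\begin{equation}\label{eq:main}
S(X)\ll C_\infty^{B}\,X\,T^{-\delta}\qquad\text{whenever } X\geq T^{n(n-1)/2+\eps}.
\end{equation}
\end{theorem}

Both forms may vary, and nothing is assumed about the type of their components at $p$. The proof uses no amplifier and no trace formula. We give three applications.

First, Theorem \ref{thm:global} implies the subconvex bound
\begin{equation}\label{eq:sub-RS}
L(\tfrac12,\pi\times\tilde\pi')\ll C_\infty^B\,C^{1/4-\delta'}\qquad\text{whenever } C\geq T^{n(n-1)+\eps},
\end{equation}
with $\delta'=\delta'(n,\eps)>0$. To see this, take $T$ large and $V\geq0$ nonzero, with Mellin transform $\tilde V$. By \eqref{eq:classical}, the identity $\tilde V(s)L^p(s)=\int_0^\infty S(X)X^{-s-1}\,dX$ holds for $\Re s>0$. Cut the integral at $X_0=T^{d+\eps/4}$ and $X_1=C^{1/2}T^\delta$, where $\delta=\delta(n,\eps/4)$. Apply \eqref{eq:main} to the middle range and \eqref{eq:classical} to the other two. For $|s-\frac12|\leq1/\log T$ this gives
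\[
L^p(s)\ll C_\infty^BT^{o(1)}\bigl(X_0^{1/2}+X_1^{1/2}T^{-\delta}+C^{1/2}X_1^{-1/2}\bigr),
\]
which saves a power over $C^{1/4}$. The Euler factor at $p$ has degree at most $n^2$, so it is $O((\log T)^{n^2})$ on some circle about $\frac12$ inside this disc. The maximum principle now yields \eqref{eq:sub-RS}.

If the components at $p$ are induced from characters $\chi_i$ and $\chi_j'$, then $C=\prod_{i,j}\cond(\chi_i/\chi'_j)$, and \eqref{eq:sub-RS} allows as many as $n-1$ of these $n^2$ factors to equal $1$. The threshold $T^{n(n-1)}$ is the typical conductor of $\pi\times\tilde\pi$. For $n=2$, the range is thus the one ``away from the QUE-like case'' studied by Hu, Michel and Nelson \cite{HMN}, and at the real place by Ye \cite{Ye} and Wang \cite{Wang}.

Second, suppose that $\cond(\omega)\leq T^{1/3}$ and take $\pi'=1\boxplus\dots\boxplus1$. Then $L(s,\pi\times\tilde\pi')=L(s,\pi)^n$, so
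\begin{equation}\label{eq:sub-std}
L(\tfrac12,\pi)\ll C_\infty^B\cond(\pi)^{1/4-\delta'}\qquad\text{whenever }\cond(\pi)\geq T^{n-1+\eps}.
\end{equation}
The uniform growth hypothesis of \cite{HN2} corresponds to $\cond(\pi)=T^n$. On $\PGL_3$, with $T$ minimal, one always has $T^2\ll\cond(\pi)\leq T^3$, so \eqref{eq:sub-std} covers the whole conductor dropping range except for its endpoint.

For instance, let $f$ be a non-CM holomorphic newform of fixed weight at least $2$ on $\Gamma_0(q)$, with $q$ a power of $p$. Let $\chi$ be a character of $p$-power conductor between $q^\eps$ and $q^{1/7}$. For odd $n$, the representation $\pi=\Sym^{n-1}f\otimes\chi$ is cuspidal \cite{NT}. Its local parameter shows that $T\asymp q^{1/2}$ (see \cite{MY}) and $\cond(\pi)\asymp T^{n-1}\cond(\chi)$. Hence every even symmetric power $L$-function of $f$ is subconvex after a twist of arbitrarily small polynomial size. For the symmetric square, compare the hybrid bound of Khan and Young \cite{KY}, and the bound of Mitra \cite{Mit} in a case without conductor drop.

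Third, still assuming $\cond(\omega)\leq T^{1/3}$, we obtain a Burgess-type estimate for the Hecke eigenvalues of a single newform:
\begin{equation}\label{eq:burgess}
\sum_{p\nmid m}\lambda_\pi(m)V(m/X)\ll C_\infty^B\,X\,T^{-\delta'}\qquad\text{whenever }X\geq T^{(n-1)/2+\eps}.
\end{equation}
Indeed, raise the sum to the $n$th power, insert a redundant smooth cutoff on $m_1\cdots m_n/X^n$, and apply Mellin inversion to each copy of $V$. The result is a rapidly convergent integral of sums of length $X^n$ attached to $\pi'=|\cdot|^{it_1}\boxplus\dots\boxplus|\cdot|^{it_n}$, to which \eqref{eq:main} applies. For $n=2$, the range in \eqref{eq:burgess} begins at the fourth root of the level.

Our starting point is Nelson's paper \cite{N1}. There, a sum over an orthonormal basis of newforms is read as an identity of operators, and is understood through a calculus for those operators that becomes exact at deep level. We take the same view on $\GL_n$, but isolate a large subspace of the Kirillov model in place of the newvector. Summing the Rankin--Selberg integral over a basis of that subspace turns $S(X)$ into a short sum of unitary operators. The analysis of these operators draws on the orbit method as developed by Howe \cite{Howe} and Nelson--Venkatesh \cite{NV}, and on the role given to cyclic vectors and the mirabolic subgroup in \cite{N2,HN1,HN2}. Subconvexity by direct estimation of a period, without amplification, goes back to Bernstein and Reznikov \cite{BR}; see also \cite{BJN}.

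In \S\ref{sec:idea} we describe the idea and prove two elementary inequalities. The main local result is stated in \S\ref{sec:local} and related to conductors in \S\ref{sec:conductor}. Theorem \ref{thm:global} is deduced from it in \S\ref{sec:deduction}. Its proof rests on a calculus (\S\ref{sec:calculus}) which we apply
\begin{enumerate}
\item through Heisenberg commutation relations, when the two local representations are far apart (\S\ref{sec:far}), and
\item through an ordinary character sum, when they are close (\S\ref{sec:near}).
\end{enumerate}

The method has clear limits. The exponent $\delta$ is very small, and $p$ is fixed. We obtain no subconvex bound when $C\leq T^{n(n-1)+o(1)}$, a range that contains the untwisted symmetric square. It would be very interesting to cross that threshold.

\section{The idea in the simplest case}\label{sec:idea}

If $n$ were $1$, then $S(X)$ would be a character sum of length $X\geq T^\eps$ to the modulus $T$. Cancellation in such sums is classical \cite{Post}: on a suitable progression the character has a polynomial phase, which Weyl differencing makes linear.

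For $n\geq2$, we shall express $S(X)$ as an average, over lattices of covolume about $T^d/X$, of sums
\[
\sum_v\langle U(v)\alpha',\alpha\rangle
\]
taken over the lattice vectors $v$ in a ball. The unitary operator $U(v)$ depends on $v$ modulo $T$ and replaces the character. We know little about the vectors $\alpha,\alpha'$, but they depend only on the lattice and on $v$ modulo $p$. The triangle inequality recovers the trivial bound for $S(X)$, so any power saving in the operator norm of $\sum_vU(v)$ suffices. The hypothesis on $X$ provides $T^\eps$ terms.

Differencing still makes sense for operators, as in the Hilbert space form of van der Corput's inequality (compare \cite{Berg}). For an operator-valued function $A$, put $\Delta_hA(t):=A(t)^*A(t+h)$. We write $\E$ for an average.

\begin{lemma}\label{lem:vdc}
Let $A(t)$, $t\in\Z$, be operators of norm at most $1$ that vanish outside an interval of $L$ integers. Let $J,s_1,\dots,s_k$ be positive integers with $s_iJ\leq L$. Then
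\[
\Bigl\|\frac1L\sum_tA(t)\Bigr\|^{2^k}\ll_k\E\,\Bigl\|\frac1L\sum_t\Delta_{s_k(r_k-r_k')}\cdots\Delta_{s_1(r_1-r_1')}A(t)\Bigr\|,
\]
the average being over $0\leq r_i,r_i'<J$.
\end{lemma}

\begin{proof}
For a unit vector $f$, write $\sum_tA(t)f=\sum_t\E_rA(t+s_1r)f$. At most $2L$ values of $t$ contribute. Cauchy--Schwarz in $t$ gives the case $k=1$, and the general case follows by iteration and convexity.
\end{proof}

In general we will understand the differenced operators only up to scalars. We therefore stop differencing a little early, and draw cancellation from their failure to commute. The following inequality is in the spirit of known bounds for sums of Pauli operators in terms of their commutation graph, as in \cite{HO}.

\begin{lemma}\label{lem:commute}
Let $A_1,\dots,A_L$ be unitary operators with $A_{t'}^*A_t=\gamma_{tt'}A_tA_{t'}^*$ for some scalars $\gamma_{tt'}$. Then $\|\sum_tA_t\|^2\leq L\,\|(\gamma_{tt'})\|$, where the norms are operator norms.
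\end{lemma}

\begin{proof}
For a unit vector $f$,
\[
\Bigl\|\sum_tA_tf\Bigr\|^2=\sum_{t,t'}\gamma_{tt'}\langle A_{t'}^*f,A_t^*f\rangle\leq\|(\gamma_{tt'})\|\sum_t\|A_t^*f\|^2.\qedhere
\]
\end{proof}

\section{The main local result}\label{sec:local}

Let $G:=\GL_n(\Q_p)$, $\fg:=M_n(\Z_p)$, $K:=\fg^\times$ and $K(j):=1+p^j\fg$. Vectors are rows unless called columns. Let $e:=(0,\dots,0,1)$, and let $P$ be its stabilizer in $G$. Put
\[
P(0):=P\cap K,\qquad P(j):=P\cap K(j),\qquad\fp:=\{Y\in\fg:eY=0\}.
\]
Let $\psi$ be an additive character with kernel $\Z_p$. As usual, it defines a character of the upper unipotent group $N$. Let $T=p^c$ with $c\geq2$, and put $\psi_T(y):=\psi(y/T)$.

The trace pairing identifies $\fp^*:=\operatorname{Hom}(\fp,\Z_p)$ with the quotient of $\fg$ by the matrices $we$, where $w$ is a column. Call $\xi\in\fg$ \emph{cyclic} if $e,e\xi,\dots,e\xi^{n-1}$ is a basis of $\Z_p^n$. This property depends only on the image of $\xi$ in $\fp^*/p\fp^*$, and is invariant under conjugation by $P(0)$. Let $\Omega\subset\fp^*$ be the set of cyclic classes.

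Let $\pi$ be a generic irreducible unitary representation of $G$, in its Whittaker model. By \cite{Bern}, restriction to $P$ is injective and the norm $\|W\|^2=\int_{N\backslash P}|W|^2$ is $G$-invariant. Put $a:=\diag(T^{1-n},\dots,T^{-1},1)$, so that $|\det a|_p=T^d$. Let $\cK\subset L^2(N\backslash P,\psi)$ be the space of right $P(c)$-invariant functions supported on $NaP(0)$. It does not depend on $\pi$.

\begin{lemma}\label{lem:space}
Suppose that $\pi^{K(c)}\neq0$. On $P$, every $W\in\pi^{K(c)}$ is supported where $|\det|_p\leq T^d$. Moreover, restriction to $P$ identifies $\cK$ with a subspace of $\pi^{K(c)}$ that is stable under $P(0)K(1)$.
\end{lemma}

\begin{proof}
Let $W\in\pi^{K(c)}$. If $W(amk)\neq0$ with $m$ diagonal and $k\in K$, then invariance under $K(c)$ forces $m_i/m_{i+1}\in\Z_p$ for all $i$. This gives the first assertion.

Some $K(c)$-fixed vector is nonzero at $a$, by the usual construction of Howe vectors. Indeed, translating by $K$, we may suppose that $W(am)\neq0$ for some $m$ as above. Then $\pi(m)W$ is nonzero at $a$ and fixed by the lower triangular subgroup of $K(c)$. Averaging over $K(c)$ does not change its value at $a$, because $\psi$ is trivial on $a(N\cap K(c))a^{-1}$.

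The group $K(c-1)$ acts on $\pi^{K(c)}$ through characters $1+Y\mapsto\psi_T(\tr\xi Y)$ with $\xi\in\fg/p\fg$. Let $\mathcal{H}$ be the sum of the eigenspaces for cyclic $\xi$. It is stable under $P(0)K(1)$, and is cut out by the action of $P(c-1)$ alone. The characters of $P(c-1)$ that occur in functions supported on $NamP(0)$ are the $P(0)$-conjugates of those $\xi$ with $\xi_{i+1,i}\equiv m_i/m_{i+1}$ and $\xi_{ij}\equiv0$ for $i>j+1$. Such a $\xi$ is cyclic precisely when every $m_i/m_{i+1}$ is a unit. Thus the projector onto $\mathcal{H}$ multiplies $W|_P$ by the characteristic function of $NaP(0)$, and $\mathcal{H}$ restricts to a nonzero $P(0)$-submodule of $\cK$.

It remains to see that $\cK$ is irreducible. It is induced from the character $\psi_T$ of $N(\Z/T)$ to $P(\Z/T)$. If $g\in P(\Z/T)$ intertwines that character with itself, then testing on the last column of $N$ shows that the upper left block of $g$ is again mirabolic. By induction $g\in N(\Z/T)$, and Mackey's criterion applies.
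\end{proof}

Now let $\pi,\pi'$ be two representations as in Lemma \ref{lem:space}. They define two unitary actions of $P(0)K(1)$ on $\cK$, which agree on $P(0)$. For $v\in e+p\Z_p^n$ we may therefore define
\[
U(v):=\pi(g)^{-1}\pi'(g)\qquad(g\in K(1),\ eg=v).
\]
These operators satisfy
\begin{equation}\label{eq:equivariance}
U(vg)=\pi(g)^{-1}U(v)\pi'(g)\qquad(g\in P(0)K(1)).
\end{equation}
By a \emph{box of step $p^b$ and side $L$} we mean a set $\{e+p^b\sum_it_iu_i:t_i\in\Z,\ 0\leq t_i<L\}$, where $u_1,\dots,u_n$ is any basis of $\Z_p^n$.

\begin{theorem}\label{thm:local}
Let $0<\eta\leq1$ and $H:=p^{18\lfloor\eta c/18\rfloor}\leq T^\eta$. There is $\delta_0=\delta_0(n,\eta)>0$ with the following property. Suppose that $c$ is large, and that the quotient of the central characters of $\pi$ and $\pi'$ has conductor at most $T^{1/3}$. Then either
\begin{enumerate}
\item[(i)] $U(v)=1$ for all $v\in e+H\Z_p^n$, or
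\item[(ii)] $\|\E_{v\in\mathcal{B}}\,U(v)\|\ll_{n,p,\eta}T^{-\delta_0}$ for every box $\mathcal{B}$ of step $p$ and side $H$.
\end{enumerate}
\end{theorem}

\section{Interpretation in terms of conductors}\label{sec:conductor}

Over $F=\Q_p$ or $\R$, with suitable measures, the local Rankin--Selberg integral is
\begin{equation}\label{eq:zeta}
\begin{split}
\Psi(s,W,W',\Phi)&=\int_{N\backslash G}W(g)\overline{W'(g)}\,\Phi(eg)|\det g|^s\,dg\\
&=\int_{F^n}\Phi(v)\int_{N\backslash P}W(hg_v)\overline{W'(hg_v)}\,|\det hg_v|^{s-1}\,dh\,dv,
\end{split}
\end{equation}
where $g_v$ is any invertible matrix with last row $v$. For $f\in\cK$, let $W_f\in\pi$ and $W_f'\in\pi'$ be the vectors restricting to $f$. We write $\E_f$ for the average over an orthonormal basis of $\cK$.

\begin{lemma}\label{lem:conductor}
Let $H\geq p$ be a power of $p$. If $U(v)=1$ for all $v\in e+H\Z_p^n$, then the conductor $C$ of $\pi\times\tilde\pi'$ is at most $H^nT^{n(n-1)}$.
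\end{lemma}

\begin{proof}
Let $\Phi$ be the characteristic function of $e+H\Z_p^n$. Taking $g_v\in K(1)$ in \eqref{eq:zeta}, we find for any unit vector $f\in\cK$ that $\Psi(s,W_f,W_f',\Phi)=H^{-n}T^{d(s-1)}$. By the local functional equation \cite{JPSS}, the product of this with $\pm\gamma(s,\pi\times\tilde\pi',\psi)$ is an integral of the same shape at $1-s$, formed from $\hat\Phi$ and from $K(c)$-fixed Whittaker functions of the contragredients.

Since $\hat\Phi$ is supported in $H^{-1}\Z_p^n$, Lemma \ref{lem:space} shows that $|\det g|\leq H^nT^d$ on the support of the latter integrand. As $s\to-\infty$, that integral is therefore $O((H^nT^d)^{-s})$. In the same limit $|\gamma(s)|\gg C^{-s}$. Hence $C\,T^{-d}\leq H^nT^d$.
\end{proof}

The hypothesis always holds for $H=T$, which gives $C\leq T^{n^2}$. Taking $\pi'$ unramified, we also get $\cond(\pi)\leq T^n$.

\section{Deduction of Theorem \ref{thm:global} from Theorem \ref{thm:local}}\label{sec:deduction}

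We return to the global setting of \S\ref{sec:intro}. Let $\sigma=1+\eps_1$ with $\eps_1>0$ arbitrarily small, and write $\preccurlyeq$ for an inequality up to a factor $O_{\eps_1}(C_\infty^{O_n(1)}T^{O_n(\eps_1)})$.

Li \cite{Li} proved that for unitary cuspidal $\tau$, the value $L(\sigma,\tau\times\tilde\tau)$ is bounded by an arbitrarily small power of the analytic conductor. By Cauchy's identity for Schur polynomials and Cauchy--Schwarz, it follows that
\begin{equation}\label{eq:Li}
\sum_{p\nmid m}|\lambda(m)|m^{-\sigma}\preccurlyeq1,
\end{equation}
and likewise for the pairs $(\pi,\pi)$ and $(\pi',\pi')$. This gives the first bound in \eqref{eq:classical}. By \eqref{eq:standing}, $L^p(s)$ is entire, and it has polynomial growth in vertical strips \cite{GS}. Moving the Mellin integral for $S(X)$ to $\Re s=-\eps_1$ and applying the functional equation gives the second bound.

We may assume that $\eps\leq1$, that $T$ is large and, by \eqref{eq:classical}, that $X\leq T^{n^2}$. Put
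\[
R:=X/T^d\geq T^\eps,\qquad\eta:=\frac{\eps}{n(n+4)},
\]
and apply Theorem \ref{thm:local} to $\pi_p,\pi_p'$. In case (i), Lemma \ref{lem:conductor} gives $C^{1/2}\leq T^{d+\eps/2}$, and \eqref{eq:classical} implies \eqref{eq:main}. From now on we assume (ii).

\subsection*{Vectors at the real place}
By \cite{DM}, we may suppose that $\tilde V=\tilde V_1\tilde V_2$ with $V_1,V_2\in C_c^\infty(\R_+^\times)$. Choose $f_\infty,f'_\infty\in C_c^\infty(N(\R)\backslash P(\R),\psi)$, depending only on $V_1$, with
\[
\int_{N\backslash P}f_\infty\overline{f'_\infty}\,|\det|^{s-1}=\tilde V_1(s).
\]
For instance, take $f_\infty$ to be a suitable $f'_\infty$ times a function of $|\det|$. These are the restrictions of Whittaker functions $W_\infty\in\pi_\infty$ and $W'_\infty\in\pi'_\infty$ \cite{JS,Jac}, and the norm of $L^2(N\backslash P)$ is again invariant \cite{Bar}.

\begin{lemma}\label{lem:arch}
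Let $D$ be a fixed element of the enveloping algebra, let $g$ lie in a fixed compact subset of $\GL_n(\R)$, and let $0\leq\theta\leq1$. Then
\[
\int_{N\backslash P}|\pi_\infty(g)DW_\infty|^2\,|\det|^\theta\ll C_\infty^{O(1)},
\]
and similarly for $W'_\infty$.
\end{lemma}

\begin{proof}
Write $h\in N\backslash P$ as $mk$, with $m$ diagonal, $m_n=1$ and $k$ orthogonal. Differentiation along a $k$-conjugate of the matrix unit $E_{i,i+1}$ multiplies the value of a Whittaker function at $h$ by a constant times $m_i/m_{i+1}$. Since $\det m=\prod_i(m_i/m_{i+1})^i$, the weight $|\det|^\theta$ may be absorbed into $d$ further derivatives. By unitarity, it remains to bound $\|DW_\infty\|$ for each fixed $D$.

We use that $D$ acts on restrictions to $P$ by a differential operator whose coefficients are polynomial in the infinitesimal character (see \cite{Jac,N2}). The reason is as follows. Modulo the right ideal generated by the elements $Z-d\psi(Z)$, $Z\in\operatorname{Lie}N$, the enveloping algebra is spanned by products of central elements with elements of the enveloping algebra of $P$. Indeed, in the filtration with $\deg E_{ij}=1+i-j$ (compare \cite{Kos}), this reduces to a fact about matrices with fixed nonzero superdiagonal and zeros above it: the last row is a polynomial in the other rows and the coefficients of the characteristic polynomial. Applying this decomposition to $\operatorname{Ad}(h)D$ computes $DW_\infty(h)$ for $h\in P$. Since $f_\infty$ is fixed and compactly supported, the bound follows.
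\end{proof}

Let $\Phi\geq0$ be the standard rescaling of a fixed bump function to one of mass $1$ supported within $T^{-\eta}$ of $e\in\R^n$. Let $\Phi^+$ be $T^{n\eta}$ times the characteristic function of the ball of radius $2T^{-\eta}$ about $e$. In \eqref{eq:zeta}, take $g_v=1+O(T^{-\eta})$. Lemma \ref{lem:arch} then gives, on $\Re s=\sigma$,
\begin{equation}\label{eq:arch}
\Psi(s,W_\infty,W'_\infty,\Phi)-\tilde V_1(s)\preccurlyeq T^{-\eta}|s|,
\end{equation}
as well as $\Psi(\sigma,W,W,\Phi^+)\preccurlyeq1$ for $W=W_\infty$ and $W=W'_\infty$.

\subsection*{Unfolding}
Realize $\pi'$ in the space of automorphic forms; if it is not cuspidal, use the leading Taylor coefficient of its Eisenstein series along a line through the origin. For $f\in\cK$, let $\varphi_f\in\pi$ and $\varphi'_f\in\pi'$ have components $W_\infty,W'_\infty$ at $\infty$, components $W_f,W_f'$ at $p$, and normalized spherical components elsewhere.

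The $P$-module $C_c^\infty(N\backslash P,\psi)$ has no coinvariants under the unipotent radical of any proper standard parabolic subgroup \cite{BZ}. So all standard constant terms of $\varphi'_f$ vanish at points $g$ with $g_p\in PK(c)$, and there $\varphi_f'$ has the same Whittaker expansion as a cusp form. The rational translates of this set cover the adelic group, so the Whittaker coefficient is not identically zero. We scale the two realizations so that their Whittaker coefficients are the products of the local functions.

For $v\in\Z^n\setminus p\Z^n$, choose $k_v\in K$ with $vk_v=e$. For $x\in\GL_n(\R)$ put
\[
\mathcal{J}(x,v):=\E_f\,\varphi_f(xk_v)\overline{\varphi'_f(xk_v)}.
\]
This is independent of the choice of $k_v$. Define $\mathcal{M}(x,v)$ and $\mathcal{M}'(x,v)$ in the same way from the pairs $(\varphi_f,\varphi_f)$ and $(\varphi'_f,\varphi'_f)$. By Lemma \ref{lem:space}, these two depend on $v$ only modulo $p$.

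Apply the Rankin--Selberg unfolding \cite{JS} with the characteristic function of $e+T\Z_p^n$ at $p$. It gives, for $\Re s>1$,
\begin{equation}\label{eq:unfold}
\int|\det x|^s\sum_{v}\Phi(vx)\mathcal{J}(x,v)\,dx=c_0\,\Psi(s,W_\infty,W'_\infty,\Phi)\,T^{d(s-1)}L^p(s).
\end{equation}
Here $x$ ranges over $\GL_n(\Z)\backslash\GL_n(\R)$, $v$ ranges over $\Z^n\setminus p\Z^n$, and $c_0>0$ depends only on $n$ and $p$. The corresponding identities for $\mathcal{M}$ and $\mathcal{M}'$, with $\Phi^+$ in place of $\Phi$, are repeated applications of Parseval's formula to nonnegative integrands. They imply the absolute convergence of \eqref{eq:unfold}.

Write $\beta(x):=V_2(1/(R|\det x|))$. By Mellin inversion, \eqref{eq:Li} and \eqref{eq:arch},
\begin{equation}\label{eq:S-I}
S(X)-c_0^{-1}T^dI\preccurlyeq XT^{-\eta},\qquad I:=\int\beta(x)\sum_v\Phi(vx)\mathcal{J}(x,v)\,dx.
\end{equation}
Since $\beta(x)\ll(R|\det x|)^\sigma$, we also have
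\begin{equation}\label{eq:mass}
\int|\beta(x)|\sum_v\Phi^+(vx)\bigl(\mathcal{M}+\mathcal{M}'\bigr)(x,v)\,dx\preccurlyeq R.
\end{equation}
Our task is to save a power of $T$ over the resulting bound $I\preccurlyeq R$. Let $\mu_1\leq\dots\leq\mu_n$ be the successive minima of the lattice $\Z^nx$, which has covolume $\asymp1/R$. Call $x$ \emph{good} if $\mu_n\leq T^{-3\eta}$.

\subsection*{Good lattices}
Choose a basis $u_1,\dots,u_n$ of $\Z^n$ with $|u_ix|\ll T^{-3\eta}$. Partition $\Z^n\setminus p\Z^n$ into blocks $\{v_0+p\sum t_iu_i:0\leq t_i<H\}$, and fix one of them. Define $\alpha,\alpha'\in\cK$ by
\[
\varphi_f(xk_{v_0})=\langle f,\alpha\rangle,\qquad\varphi'_f(xk_{v_0})=\langle f,\alpha'\rangle\qquad(f\in\cK).
\]
For $v$ in the block we may take $k_v=k_{v_0}g^{-1}$, where $g\in K(1)$ and $eg=vk_{v_0}$. Hence
\[
\mathcal{J}(x,v)=\frac{\langle U(vk_{v_0})\alpha',\alpha\rangle}{\dim\cK},\qquad\mathcal{M}(x,v)=\frac{\|\alpha\|^2}{\dim\cK},\qquad\mathcal{M}'(x,v)=\frac{\|\alpha'\|^2}{\dim\cK}.
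\]
The vectors $vk_{v_0}$ form a box of step $p$ and side $H$. The vectors $vx$ lie within $O(T^{-2\eta})$ of one another, so that
\[
\Phi(vx)=\Phi(v_0x)+O(T^{-\eta}\Phi^+(vx)),\qquad\Phi(v_0x)\ll\Phi^+(vx).
\]
By (ii), the sum over the block satisfies
\[
\sum_v\Phi(vx)\mathcal{J}(x,v)\ll(T^{-\delta_0}+T^{-\eta})\sum_v\Phi^+(vx)\bigl(\mathcal{M}\mathcal{M}'\bigr)^{1/2}(x,v).
\]
By \eqref{eq:mass}, the good $x$ contribute $\preccurlyeq(T^{-\delta_0}+T^{-\eta})R$ to $I$.

\subsection*{The remaining lattices}
Here we use that $\pi$ is cuspidal. Since $\mu_1\ll R^{-1/n}\leq T^{-(n+4)\eta}$, for $x$ not good we have
\[
\sum_v\Phi^+(vx)\ll T^{n\eta}\prod_i(1+\mu_i^{-1})\ll T^{(n+3)\eta}\mu_1^{1-n}\ll T^{-\eta}\mu_1^{-n\sigma}.
\]
As $K(1)$ has bounded index in $K$, we have $\mathcal{M}(x,v)\ll\mathcal{M}(x):=\E_f\int_K|\varphi_f(xk)|^2\,dk$. Integrating first over the center, under which $\mathcal{M}(x)$ is invariant, we obtain
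\[
\int|\beta(x)|\,\mu_1^{-n\sigma}\mathcal{M}(x)\,dx\ll R^\sigma\int|\det x|^\sigma\sum_{0\neq v\in\Z^n}\exp(-|vx|^2)\,\mathcal{M}(x)\,dx.
\]
The last integral is a Rankin--Selberg integral for $\pi\times\tilde\pi$ with spherical Schwartz function. In \eqref{eq:zeta}, take $g_v$ to be a scalar times an element of the maximal compact subgroup. The factor at $\infty$ is then $\preccurlyeq1$ by Lemma \ref{lem:arch}, the factor at $p$ is $\ll T^{d\eps_1}$ by Lemma \ref{lem:space}, and the remaining product is $\preccurlyeq1$ by \eqref{eq:Li}.

So these $x$ contribute $\preccurlyeq T^{-\eta}R$ to the $\mathcal{M}$-part of \eqref{eq:mass}. By Cauchy--Schwarz, they contribute $\preccurlyeq T^{-\eta/2}R$ to $I$. In view of \eqref{eq:S-I}, Theorem \ref{thm:global} follows with any $\delta<\min(\delta_0,\eta/2)$.

\section{A calculus for the operators $U(v)$}\label{sec:calculus}

The rest of the article proves Theorem \ref{thm:local}. Implied constants now depend only on $n,p,\eta$. Put
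\[
\ell:=\lfloor\eta c/18\rfloor,\qquad j:=\lfloor c/2\rfloor-\ell.
\]
For large $c$ we have $2j<c$ and $3j\geq c+5$.

\subsection*{Phase space}
For a monic $Q\in\Z_p[x]$ of degree $n$, let $\mathcal{O}_Q$ be the set of cyclic matrices with characteristic polynomial $Q$. Conjugation by the matrix with rows $e\xi^{n-1},\dots,e\xi,e$ puts $\xi\in\mathcal{O}_Q$ in companion form. So $P(0)$ acts simply transitively on $\mathcal{O}_Q$.

Given a second such polynomial $Q'$, define a linear functional on $\Z_p[x]/(Q')$ by
\[
\Lambda(q):=\text{the coefficient of $x^{-1}$ in the expansion of $qQ/Q'$ at infinity.}
\]
For $\xi'\in\mathcal{O}_{Q'}$ one has $\det(x-\xi'+we)=Q'(x)(1+e(x-\xi')^{-1}w)$. Thus $\xi'-we$ lies in $\mathcal{O}_Q$ for exactly one column $w$, namely the one with
\begin{equation}\label{eq:w}
e\,q(\xi')\,w=\Lambda(q)\qquad\text{for all }q.
\end{equation}
It follows that each $\mathcal{O}_Q$ maps bijectively onto $\Omega$. Write $z\mapsto\xi_Q(z)$ for the inverse. All of this remains true modulo any power of $p$.

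The centralizer of a cyclic $\xi$ is $\fc_\xi:=\Z_p[\xi]$, and $\fg=\fp\oplus\fc_\xi$. For $Y\in\fg$, the differential of $z\mapsto\tr(\xi_Q(z)Y)$ is the $\fp$-component of $Y$. The map $Y\mapsto[Y,\xi]$ is an isomorphism $\fp\to\fp^*$. Indeed, if $[Y,\xi]\equiv we$ modulo $p$, then pairing with the powers of $\xi$ gives $w\equiv0$, whence $Y\equiv0$.

The Hamiltonian vector field of a function $F$ on $\Omega$ is the image of $[dF,\xi]$ in $\fp^*$, and the Poisson bracket is $\{F_1,F_2\}=\tr(\xi[dF_1,dF_2])$. Neither depends on the lift $\xi$ of $z$. On each $\mathcal{O}_Q$ they are the usual conjugation-invariant ones.

\subsection*{Cells}
For $z\in\Omega$, let $\cK_z\subset\cK$ be the subspace on which $P(c-j)$ acts by $\exp Y\mapsto\psi_T(\langle z,Y\rangle)$. We call it a \emph{cell}. By the proof of Lemma \ref{lem:space}, $\cK$ is the orthogonal sum of the cells, with $z$ taken modulo $p^j$. For $Y\in p^j\fp$, define an operator on $\cK_z$ by
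\[
\rho_z(Y):=\psi_T(-\langle z,Y\rangle)\,\pi(\exp Y).
\]
It does not depend on $\pi$. Since $3j\geq c+5$, the Campbell--Hausdorff formula gives
\begin{equation}\label{eq:heis}
\rho_z(Y_1)\rho_z(Y_2)=\psi_T\bigl(\tfrac12\langle z,[Y_1,Y_2]\rangle\bigr)\rho_z(Y_1+Y_2).
\end{equation}
In particular, $\rho_z(Y)$ depends only on $Y$ modulo $p^{2j}$.

\begin{lemma}\label{lem:cells}
The operators $\rho_z(Y)$ act irreducibly on $\cK_z$. There is a monic $Q\in\Z_p[x]$, depending on $\pi$, with the following property. For all $z\in\Omega$ and $Y\in p^j\fg$, the operator $\pi(\exp Y)$ acts on $\cK_z$ by
\begin{equation}\label{eq:orbit}
\psi_T(\tr\xi Y)\,\rho_z(Y_\fp),
\end{equation}
where $\xi=\xi_Q(z)$ and $Y_\fp$ is the $\fp$-component of $Y$ in $\fp\oplus\fc_\xi$.
\end{lemma}

\begin{proof}
The group $P(0)/P(j)$ permutes the cells simply transitively, and $\dim\cK=[P(0):P(c)]\,T^{-d}$. As $\fp$ has rank $2d$, each cell has dimension $p^{d(c-2j)}$. The commutator pairing of \eqref{eq:heis} is nondegenerate on $p^j\fp/p^{c-j}\fp$, a group of order $p^{2d(c-2j)}$. Irreducibility follows from the Stone--von Neumann theorem.

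Fix a cell. Since $[K(j),K(c-j)]\subset K(c)$, the cell is stable under $K(j)$, and by Schur's lemma $K(c-j)$ acts on it through a character $\exp Y\mapsto\psi_T(\tr\xi_0Y)$. The cyclic matrix $\xi_0$ is determined modulo $p^j$. For any $\xi\equiv\xi_0$ modulo $p^j$, the operators
\[
\rho_\xi(Y):=\psi_T(-\tr\xi Y)\pi(\exp Y)\qquad(Y\in p^j\fg)
\]
on the cell satisfy the analogue of \eqref{eq:heis}, and depend only on $Y$ modulo $p^{2j}$.

For $Y\in p^j\fc_{\xi_0}$, the operator $\rho_{\xi_0}(Y)$ commutes with all the others, so it is a scalar. These scalars form a character of $p^j\fc_{\xi_0}/p^{c-j}\fc_{\xi_0}$. Because $Y\mapsto eY$ identifies $\fc_{\xi_0}$ with $\Z_p^n$, that character is $\psi_T(eYw)$ for some column $w\equiv0$ modulo $p^j$. Put $\xi:=\xi_0+we$. Then $\rho_\xi$ is trivial on $p^j\fc_{\xi_0}+p^{2j}\fg$, which contains $p^j\fc_\xi$. Hence $\rho_\xi(Y)=\rho_\xi(Y_\fp)$.

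This is \eqref{eq:orbit} at the image of $\xi$ in $\Omega$, with $Q$ the characteristic polynomial of $\xi$. Conjugation by $P(0)$ gives it everywhere.
\end{proof}

Let $\kappa$ be an analytic bijection of $\Omega$ whose derivative $D\kappa(z)$ is everywhere an automorphism of $\fp^*$. We say that a unitary operator $A$ on $\cK$ \emph{covers} $\kappa$ if
\[
A\cK_z=\cK_{\kappa(z)},\qquad\rho_{\kappa(z)}(Y)\,A=A\,\rho_z(D\kappa(z)^*Y)\qquad(z\in\Omega,\ Y\in p^j\fp).
\]
By the chain rule, this relation is compatible with products and inverses.

Let $Q,Q'$ be attached to $\pi,\pi'$ by Lemma \ref{lem:cells}. For $g\in K(1)$, let $S_g$ and $S'_g$ be the maps of $\Omega$ induced by $\xi\mapsto g\xi g^{-1}$ on $\mathcal{O}_Q$ and $\mathcal{O}_{Q'}$ respectively.

\begin{lemma}\label{lem:calculus}\leavevmode
\begin{enumerate}
\item[(a)] For $g\in K(1)$, the operator $U(eg)$ covers $S_g^{-1}S'_g$.
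\item[(b)] Suppose that $A$ covers $\kappa$, and that at some $z$ we have $\zeta:=\kappa(z)-z\equiv0$ and $D\kappa(z)\equiv1$ modulo $p^j$. Then $A$ acts on $\cK_z$ by a scalar multiple of $\rho_z(Y)$, where $Y\in p^j\fp$ is the element for which $[Y,\xi_Q(z)]$ has image $\zeta$. If $\zeta\equiv0$ modulo $p^{c-j}$, then $A$ is scalar on $\cK_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{eq:orbit} to both sides of $\pi(\exp Y)\pi(g)=\pi(g)\pi(\exp g^{-1}Yg)$. For $Y\in\fp$, the $\fp$-component of $g^{-1}Yg$ is $DS_g(z)^*Y$. So $\pi(g)$ covers $S_g$, and likewise $\pi'(g)$ covers $S'_g$. This proves (a).

In (b), the hypotheses give $A^{-1}\rho_z(Z)A=\psi_T(\langle\zeta,Z\rangle)\rho_z(Z)$ for $Z\in p^j\fp$. By \eqref{eq:heis}, the operator $\rho_z(Y)$ satisfies the same relation. Schur's lemma completes the proof.
\end{proof}

Let $\nu\in[0,\infty]$ be the largest exponent for which $Q\equiv Q'$ modulo $p^\nu$. The maps $S_g$ and $S'_g$ are rational, with denominators that are units. Near any $z_0\in\Omega$, they are therefore given by power series over $\Z_p$ in the entries of $g-1$ and $z-z_0$, valid when those entries lie in $p\Z_p$. The two series are congruent modulo $p^\nu$, and both reduce to the identity when $g=1$.

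\subsection*{Two reductions}
If $p^{b-1}L$ divides $H=p^{18\ell}$, then a box of step $p$ and side $H$ is a disjoint union of $K(1)$-translates of boxes of step $p^b$ and side $L$. By \eqref{eq:equivariance}, it suffices for (ii) to treat all boxes of the latter shape.

Next, let $D$ range over a compact family of nonzero homogeneous polynomials on $\Z_p^n$ of a fixed positive degree. For every basis $u_1,\dots,u_n$ there is a vector
\begin{equation}\label{eq:direction}
u=\sum_im_iu_i,\quad m_i\in\Z,\ 0\leq m_i\leq\deg D,\qquad\text{with }|D(u)|_p\gg1.
\end{equation}
Indeed, $D$ cannot vanish on that grid, and the lower bound is uniform by compactness. The box of step $p^b$ and side $L$ attached to this basis is a disjoint union of $O(L^{n-1})$ progressions with difference $p^bu$, each having at most $L$ terms.

\section{Proof for distant representations}\label{sec:far}

Assume that $\nu<c/2-4\ell$. We prove (ii). Put
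\[
k:=\lceil18/\eta\rceil,\qquad b:=\lfloor\ell/k\rfloor,\qquad L:=p^\ell.
\]

\subsection*{The differenced maps}
Let $u\in\Z_p^n$ and $g(\tau):=1+\tau\,{}^te\,u$, so that $eg(\tau)=e+\tau u$. For $\xi'\in\mathcal{O}_{Q'}$, let $y$ be the polynomial of degree less than $n$ with $u=e\,y(\xi')$. Define functions on $\Omega\cong\mathcal{O}_{Q'}$ by
\[
F_m:=\Lambda_0(y^m),\qquad\Lambda_0:=p^{-\nu}\Lambda.
\]
By the definition of $\nu$, the functional $\Lambda_0$ takes values in $\Z_p$, and $\Lambda_0(x^i)$ is a unit for some $i<n$.

\begin{lemma}\label{lem:difference}
For $\tau,h_1,\dots,h_k\in p\Z_p$, the operator $\Delta_{h_k}\cdots\Delta_{h_1}U(e+\tau u)$, with differences taken in $\tau$, covers a map of the form
\[
z\mapsto z+p^\nu h_1\cdots h_k\,Z(\tau,h,z).
\]
Here $Z$ is locally a power series over $\Z_p$, and $Z(\tau,0,\cdot)$ is the Hamiltonian vector field of
\[
\partial_\tau^{k-1}\sum_{m\geq1}(-\tau)^{m-1}F_m.
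\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:calculus}(a), the operator covers the map $\kappa^{(k)}_\tau$ defined by
\[
\kappa^{(0)}_\tau=S_{g(\tau)}^{-1}S'_{g(\tau)},\qquad\kappa^{(i)}_\tau=(\kappa^{(i-1)}_\tau)^{-1}\kappa^{(i-1)}_{\tau+h_i}.
\]
This map is the identity modulo $p^\nu$, and also whenever some $h_i$ vanishes. That gives the stated form. Working modulo the squares of the $h_i$, we see that each difference after the first differentiates the leading vector field in $\tau$. So it suffices to treat $k=1$.

Write $g=g(\tau)$ and $g(\tau+h)=g_1g$, so that $g_1=1+hY$ with $eY=ug^{-1}$. Then
\[
\kappa^{(1)}_\tau=(S'_g)^{-1}\,S_{g_1}^{-1}S'_{g_1}\,S'_g.
\]
The derivative of $S_{g_1}^{-1}S'_{g_1}$ at $h=0$ has Hamiltonian $\tr((\xi_{Q'}-\xi_Q)Y)=ug^{-1}w$, with $w$ as in \eqref{eq:w}. We must evaluate this function at $g\xi'g^{-1}$. There \eqref{eq:w} reads $eg\,q(\xi')\,g^{-1}w=\Lambda(q)$. Since $eg=e(1+\tau y(\xi'))$, we have $u=eg\,q(\xi')$ for $q=y/(1+\tau y)\in\Z_p[x]/(Q')$. The Hamiltonian is therefore $\Lambda(y/(1+\tau y))$, as required.
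\end{proof}

The next lemma is the crux, and the only place where the central characters enter.

\begin{lemma}\label{lem:bracket}
For each $z\in\Omega$, the function $D_z(u):=\{F_{k+1},F_{k+2}\}(z)$ belongs to a compact family, depending only on $n,p,k$, of nonzero homogeneous polynomials of degree $2k+3$ in $u$.
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{eq:bracket}
\{F_m,F_{m+1}\}=-\frac{m(m+1)}2\,(\Lambda_0\otimes\Lambda_0)\left(\bigl(y(x)y(x')\bigr)^{m-1}\frac{(y(x)-y(x'))^3}{x-x'}\right).
\end{equation}
This is an algebraic identity in $\xi'$, $u$ and $Q$. We may therefore check it over an algebraic closure, when $\xi'$ has distinct eigenvalues $\beta_i$. Then $F_m=\sum_ic_iy_i^m$, where $y_i=y(\beta_i)$ and the residues $c_i$ are constant on the conjugacy class.

If $r_i$ is a column eigenvector for $\beta_i$, then $y_i=ur_i/er_i$. In an eigenbasis with $er_i=1$, first order perturbation theory gives
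\[
dy_i=\sum_{l\neq i}\frac{y_l-y_i}{\beta_i-\beta_l}\,d\xi'_{li},\qquad\text{whence}\qquad\{y_i,y_l\}=\frac{(y_i-y_l)^2}{\beta_i-\beta_l}\quad(i\neq l).
\]
Expanding the bracket and symmetrizing in $i,l$ yields \eqref{eq:bracket}.

Take $Y$ scalar in \eqref{eq:orbit}. The central characters agree on $1+p^j\Z_p$, so $\Lambda(1)=\tr\xi_{Q'}-\tr\xi_Q$ is divisible by $p^{c-j}$. As $\nu<c-j$, we get $\Lambda_0(1)\in p\Z_p$. Thus $\Lambda_0$ is integral and primitive, with $\Lambda_0(1)\in p\Z_p$. The triples $(Q',\Lambda_0,z)$ satisfying these conditions form a compact set. It remains to show that $D_z\neq0$ for each of them.

As $u$ varies, $y$ runs over all polynomials of degree less than $n$. Suppose that $D_z=0$. Substituting $y=1+tq$ in \eqref{eq:bracket} and taking the coefficient of $t^3$, we find that
\[
(\Lambda_0\otimes\Lambda_0)\left(\frac{(q(x)-q(x'))^3}{x-x'}\right)=0
\]
for all $q$ of degree less than $n$. Differentiating in $q$ along the polynomial $x$ gives $\Lambda_0(1)\Lambda_0(q^2)=\Lambda_0(q)^2$. This fails modulo $p$ when $\Lambda_0(q)$ is a unit.
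\end{proof}

\subsection*{The estimate}
Consider a box of step $p^b$ and side $L$. By Lemma \ref{lem:bracket}, there is $b_0=O(1)$ such that $\Omega$ is covered by the sets
\[
\Omega_u:=\{z:\ord D_z(u)\leq b_0\},
\]
with $u$ among the boundedly many vectors in \eqref{eq:direction}. Membership in $\Omega_u$ depends only on $z$ and $u$ modulo $p^{b_0+1}$. For large $c$ we have $b>b_0$, so the sum $\cK_u$ of the cells indexed by $\Omega_u$ is stable under both actions of $K(b)$.

It suffices to bound the average over the box on each $\cK_u$. Split the box into progressions with difference $p^bu$, and move the first term of each to $e$ by \eqref{eq:equivariance}. This changes $u$ only by a multiple of $p^b$. We are reduced to showing that, on $\cK_u$,
\begin{equation}\label{eq:line}
\Bigl\|\sum_{t\in\mathcal{I}}U(e+p^btu)\Bigr\|\ll LT^{-\delta_0}\qquad\text{for every interval }\mathcal{I}\subset[0,L).
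\end{equation}

The integer $\lceil c/2\rceil-2b-\nu$ lies between $kb$ and $k\ell$. Write it as $a_1+\dots+a_k$ with $b\leq a_i\leq\ell$. Apply Lemma \ref{lem:vdc} with $s_i=p^{a_i-b}$ and $J=p^b$. In the variable $\tau=p^bt$, the differences are $h_i=p^{a_i}(r_i-r_i')$. Outside a set of proportion $O(p^{-b/(4k)})$, which we treat trivially, we have
\[
\ord(p^\nu h_1\cdots h_k)=\lceil c/2\rceil-2b+\theta,\qquad0\leq\theta\leq b/4.
\]
This valuation is at least $j$. Fix such $h$, and denote the differenced operators by $A_t$. By Lemmas \ref{lem:difference} and \ref{lem:calculus}(b), they preserve each cell $\cK_z$, and act there by multiples of
\[
\rho_z\bigl(p^\nu h_1\cdots h_k\,Y(\tau,h)\bigr).
\]
Here $Y$ is a power series with coefficients in $\fp$, and
\[
\pm Y(\tau,0)=(k-1)!\,dF_k-k!\,\tau\,dF_{k+1}+\tfrac12(k+1)!\,\tau^2\,dF_{k+2}-\dotsb.
\]

Fix $z\in\Omega_u$. By \eqref{eq:heis}, Lemma \ref{lem:commute} applies on $\cK_z$ with
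\[
\gamma_{tt'}=\psi_T\bigl((p^\nu h_1\cdots h_k)^2\,\Theta(p^bt,p^bt')\bigr),\qquad\Theta(\tau,\tau'):=\langle z,[Y(\tau,h),Y(\tau',h)]\rangle.
\]
The series $\Theta$ is alternating, so
\[
\Theta(\tau,\tau')=\Theta(\tau,0)+\Theta(0,\tau')+\tau\tau'(\tau'-\tau)\,\Theta_1(\tau,\tau',h)
\]
for a power series $\Theta_1$ over $\Z_p$. Its constant term is $-\frac12k!\,(k+1)!\,D_z(u)$, which has bounded valuation.

The first two summands multiply the matrix $(\gamma_{tt'})$ by unitary diagonal matrices. In the third, the coefficient $T^{-1}(p^\nu h_1\cdots h_k)^2p^{3b}$ has valuation $-b+2\theta$ or $-b+2\theta+1$. The arguments of $\Theta_1$ lie in $p^b\Z_p$, so we may replace $\Theta_1$ by its constant term. Thus $(\gamma_{tt'})_{0\leq t,t'<L}$ has the same norm as the matrix
\[
\Gamma:=\bigl(\psi(\epsilon\,tt'(t'-t)/p^r)\bigr),\qquad\text{for some }\epsilon\in\Z_p^\times\text{ and }b/2-O(1)\leq r\leq b.
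\]
Since $p^r\mid L$, the entries of $\Gamma^*\Gamma$ are complete quadratic Gauss sums, and
\[
(\Gamma^*\Gamma)_{t_1t_2}\ll L\,p^{-r/2}\gcd(t_1-t_2,p^r)^{1/2}.
\]
Summing along a row gives $\|\Gamma\|^2\ll L^2p^{-r/2}$. The same bound holds for every submatrix. By Lemma \ref{lem:commute}, the sum of the $A_t$ over any subinterval has norm $\ll Lp^{-b/16}$ on each cell, and hence on $\cK_u$.

Lemma \ref{lem:vdc} now bounds the left side of \eqref{eq:line} by $O(Lp^{-b/(k2^{k+2})})$. As $b\gg_\eta c$, this proves (ii).

\section{Proof for nearby representations}\label{sec:near}

Assume finally that $\nu\geq c/2-4\ell$. Put $b:=6\ell$ and $L:=p^{2b}$, so that $H=p^{3b}$.

For $g\in K(b)$, the map $S_g^{-1}S'_g$ and its derivative are congruent to the identity modulo $p^{\nu+b}$, and $\nu+b\geq c-j$. By Lemma \ref{lem:calculus}, $U(eg)$ is scalar on each cell.

Fix $z\in\Omega$, and let $\fc$ be the centralizer of $\xi_{Q'}(z)$. The map $g\mapsto eg$ identifies the abelian group $1+p^b\fc$ with $e+p^b\Z_p^n$. For $g$ in this group, let $\chi(g)$ be the scalar by which $U(eg)$ acts on $\cK_z$. Since $\pi'(g)$ preserves $\cK_z$, it follows from \eqref{eq:equivariance} that $\chi$ is a character.

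Let $r\geq b$ be least such that $\chi$ is trivial on $1+p^r\fc$. Then $r\leq c$. By \eqref{eq:equivariance} and the transitivity of $P(0)$ on $\Omega$, the integer $r$ does not depend on $z$. If $r\leq3b$, then (i) holds.

Suppose that $r>3b$. We prove (ii) by the classical argument recalled in \S\ref{sec:idea}. Write $\chi(g)=\psi(p^{-r}\Lambda_1(\log g))$, where $\Lambda_1:\fc\to\Z_p$ is linear and surjective. Put $k:=\lfloor r/b\rfloor-2$, so that $1\leq k\ll1$.

The polynomial $y\mapsto\Lambda_1(y^{k+1})$ on $\fc\cong\Z_p^n$ is nonzero, since its derivative at $1$ is $(k+1)\Lambda_1$, and it ranges over a compact family. By \eqref{eq:direction} and the multiplicativity of $\chi$, it suffices to prove that
\begin{equation}\label{eq:char}
\sum_{t\in\mathcal{I}}\chi(1+p^bty)\ll LT^{-\delta_0}
\end{equation}
for intervals $\mathcal{I}\subset[0,L)$ and for $y\in\fc$ with $\ord\Lambda_1(y^{k+1})=O(1)$.

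Write $r-2b=a_1+\dots+a_k$ with $b\leq a_i\leq2b$. Apply Lemma \ref{lem:vdc} with $s_i=p^{a_i-b}$ and $J=p^b$, and put $h_i=p^{a_i}(r_i-r'_i)$ as before. Outside a set of proportion $O(p^{-b/(4k)})$, we have $\ord(h_1\cdots h_k)=r-2b+\theta$ with $0\leq\theta\leq b/4$.

The $k$-fold difference of $\tau\mapsto\Lambda_1(\log(1+\tau y))$ equals $h_1\cdots h_k$ times a power series in $\tau$ over $\Z_p$. That series is congruent modulo $p^{b-1}$ to the $k$th derivative, so its linear coefficient is congruent to $\pm k!\,\Lambda_1(y^{k+1})$.

Substitute $\tau=p^bt$ and multiply by $p^{-r}$. The terms of degree at least two in $t$ become integral, while the linear coefficient has valuation $-b+\theta+O(1)$ and at least $-b$. The differenced summand is therefore a constant times a nontrivial additive character of $t$, of period at most $p^b$. Its sum over any interval is at most $p^b=Lp^{-b}$ in absolute value.

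Lemma \ref{lem:vdc} now gives \eqref{eq:char}. This completes the proof of Theorem \ref{thm:local}, and with it that of Theorem \ref{thm:global}.

\end{document}
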